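\documentclass[10pt,centertags]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Harmonicity of radial measures]{Harmonicity of radial
quasiconformal measures and a characterization of Poisson boundaries}
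\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a countable nonelementary group act by isometries on an arbitrary
$\delta$-hyperbolic space. We show that a quasiconformal measure class
contains a stationary measure if and only if the radial limit set has full
measure. For proper actions it is then the Poisson boundary of a symmetric
random walk. If the quasiconformal measure is continuous, it can itself be
taken as the harmonic measure. For Patterson--Sullivan measures of
divergence type groups in CAT$(-1)$ spaces, the walk can be given a finite
first moment exactly when the Bowen--Margulis--Sullivan measure is finite,
and an exponential moment exactly when the group is strongly positively
recurrent. In the course of the proofs we show that a nonsingular action of
any countable group is a Poisson boundary, up to a change of measure within
its class, if and only if it is amenable and strongly approximately
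transitive.
\end{abstract}
\maketitle

Every bounded harmonic function on $\HH^2$ is obtained by integrating a
bounded function on the circle at infinity against the translates of
Lebesgue measure. Furstenberg \cite{Fur} discovered that a lattice inherits
this representation: it carries a random walk whose bounded harmonic
functions are given by the same formula. We study the resulting inverse
problem, in which the boundary measure is prescribed and the walk is to be
found.

Let $\Ga$ be a countable group and $\mu\in\Prob(\Ga)$. The $\mu$-walk is
$w_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$. We
call $\mu$ \emph{nondegenerate} if its support generates $\Ga$ as a
semigroup, and \emph{symmetric} if it equals
$\check\mu(\ga):=\mu(\ga^{-1})$. A probability measure $\nu$ on a
$\Ga$-space $B$ is \emph{$\mu$-stationary} if
$\mu*\nu:=\sum\mu(\ga)\ga\nu$ equals $\nu$. In that case, for
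$f\in L^\infty(B,\nu)$, the function $h_f(g)=g\nu(f)$ is
\emph{$\mu$-harmonic}, meaning that $h_f(g)=\sum\mu(\ga)h_f(g\ga)$. The
space $(B,\nu)$ is the \emph{Poisson boundary} if $f\mapsto h_f$ is an
isometry onto the bounded $\mu$-harmonic functions. An equivariant quotient
of the Poisson boundary is a \emph{$\mu$-boundary}. For a continuous action
on a Polish space, a stationary measure $\nu$ gives a $\mu$-boundary
exactly when $w_n\nu$ almost surely converges to a Dirac mass.

For lattices and recurrent covers, Lebesgue measure can be realized by
discretizing Brownian motion \cite{Fur,LS}, and the walk can be made
symmetric \cite{BL}. See \cite{ALSW,Der} for lattices in locally compact
groups. Connell and Muchnik \cite{CM1} took up quasiconformal measures on
the boundary of a hyperbolic space $X$, where no diffusion is available.
They proved that a continuous quasiconformal measure carried by the radial
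limit set is stationary, under two further assumptions: $X$ is uniformly
quasigeodesic and Gromov product bounded, and either the action is
quasiconvex cobounded or the measure belongs to a bounded density. They
obtained the Poisson boundary for Lipschitz measures and convex cobounded
actions on CAT$(-1)$ spaces, and left open whether the walk can be
symmetric.

Their construction was extended to Gibbs measures in \cite{CM2}.
Exponential moments were obtained for convex cocompact Kleinian groups by
Li \cite[Appendix]{LNP} and Leclerc \cite{Lec}, and for the Thurston
measure by Eskin and Rafi \cite{ER}. The Patterson--Sullivan measure of a
word metric is known to be a combination of translates of hitting measures
\cite{GTT}. In the other direction, walks with finite support or very light
tails tend to have singular hitting measures \cite{GMM,Ben,KT,Bog}.

The goal of this paper is to replace the sufficient conditions of
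\cite{CM1} by necessary and sufficient ones. Let $\Ga$ act by isometries on
a $\delta$-hyperbolic metric space $(X,d)$, which need be neither proper
nor geodesic. Fix $o\in X$ and put $|\ga|=d(o,\ga o)$. We assume that the
action is \emph{nonelementary}, that is, the limit set $\La\subset\pa X$
has at least three points. The action is \emph{proper} if
$\{\ga:|\ga|\le r\}$ is finite for all $r$. Let $\nu$ be an
$\alpha$-quasiconformal probability measure on $\La$, with $\alpha>0$. We
call $\nu$ \emph{radial} if the radial limit set $\La_r$ is conull, and
\emph{continuous} if all the derivatives $d\ga\nu/d\nu$ are continuous on
some conull set. Section \ref{sec:back} has the definitions.

\begin{theorem}[Stationarity]\label{thm:stat}
The following are equivalent.
\begin{enumerate}
\item[(a)] The measure $\nu$ is radial.
\item[(b)] Some probability measure $\nu'$ equivalent to $\nu$ is
stationary for some nondegenerate $\mu$.
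\end{enumerate}
For every such pair, $(\La,\nu')$ is a $\mu$-boundary. If $\nu$ is radial
and continuous, one can take $\nu'=\nu$. In that case every probability
measure $f\nu$, with $f$ lower semicontinuous and uniformly positive, also
equals $\mu*\nu$ for some $\mu$.
\end{theorem}

\begin{theorem}[Poisson Boundary]\label{thm:poisson}
If the action is proper, then {\rm(a)} and {\rm(b)} are equivalent to:
\begin{enumerate}
\item[(c)] There are a symmetric $\mu$ of full support and a probability
measure $\nu'$ equivalent to $\nu$ such that $(\La,\nu')$ is the Poisson
boundary of $(\Ga,\mu)$.
\end{enumerate}
One can take $\nu'$ arbitrarily close to $\nu$ in total variation, and
equal to $\nu$ if $\nu$ is continuous.
\end{theorem}

This answers the question of \cite{CM1} on symmetric walks for proper
actions. Section \ref{sec:ex} shows that the answer is negative without
properness, and that $\nu'=\nu$ can be impossible without continuity.

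Recall that $\Ga$ is of \emph{divergence type} if its critical exponent
$\delta(\Ga)$ is finite and $\sum e^{-\delta(\Ga)|\ga|}=\infty$. A proper
action of divergence type has a radial quasiconformal measure
\cite[Theorem 1.4.1]{DSU}. The converse is Lemma \ref{lem:shadow}. Hence:

\begin{corollary}
A proper nonelementary action has a quasiconformal measure class which is a
Poisson boundary if and only if it is of divergence type. In particular,
the Patterson--Sullivan class of every word metric on a nonelementary
hyperbolic group is the Poisson boundary of a symmetric random walk.
\end{corollary}

For conformal measures we also determine which moments can be achieved. We
say that $\mu$ has a \emph{finite first moment} if
$\sum\mu(\ga)|\ga|<\infty$, and an \emph{exponential moment} if
$\sum\mu(\ga)e^{c|\ga|}<\infty$ for some $c>0$.

\begin{theorem}[Moments]\label{thm:moment}
Let $X$ be a proper CAT$(-1)$ space, let the action be proper, and let
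$\nu$ be conformal and radial.
\begin{enumerate}
\item $\nu$ is stationary for a nondegenerate $\mu$ with finite first
moment if and only if the Bowen--Margulis--Sullivan measure is finite.
\item $\nu$ is stationary for a nondegenerate $\mu$ with an exponential
moment if and only if $\Ga$ is strongly positively recurrent.
\end{enumerate}
For every such $\mu$, the Poisson boundary is $(\La,\nu)$.
\end{theorem}

Connell and Muchnik recognize the Poisson boundary by means of an entropy
criterion, which they verify through the first moment. By Theorem
\ref{thm:moment}, that route cannot reach every group of divergence type.
We use instead a solution of the inverse problem for arbitrary actions.

Let $(B,\nu)$ be a standard nonsingular $\Ga$-space. Following Jaworski
\cite{Jaw}, it is \emph{strongly approximately transitive} (SAT) if
$\sup_\ga\ga\nu(A)=1$ whenever $\nu(A)>0$. We call it \emph{symmetrically
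SAT} if
\[
\sup_\ga\ \min\{\ga\nu(A),\ga^{-1}\nu(A)\}=1\quad\text{whenever }\nu(A)>0.
\]
Both properties depend only on the measure class.

\begin{theorem}[Characterization]\label{thm:abstract}
Let $\Ga$ be any countable group and $(B,\nu)$ a standard nonsingular
$\Ga$-space. There are a nondegenerate $\mu$ and a probability measure
$\nu'$ equivalent to $\nu$ such that $(B,\nu')$ is the Poisson boundary of
$(\Ga,\mu)$ if and only if the action is amenable and SAT. One can take
$\mu$ symmetric if and only if the action is amenable and symmetrically
SAT.
\end{theorem}

The necessity of amenability is due to Zimmer \cite{Zim}, and that of SAT
to Jaworski \cite{Jaw}. When $B$ is a point, the theorem is the result of
Kaimanovich--Vershik \cite{KV} and Rosenblatt \cite{Ros} that an amenable
group has a symmetric walk with trivial boundary. Amenable ergodic actions
were known to be boundaries of matrix-valued, time-dependent walks
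\cite{AEG}.

\begin{remarks}
Theorem \ref{thm:moment}(2) applies to geometrically finite Kleinian groups
with cusps. A remark in \cite[Appendix]{LNP} states that exponential
moments are impossible in that case. The obstruction for nonuniform
lattices \cite{GLJ} concerns the first moment in a word metric, so it only
limits the size of the exponent $c$. Compare the discussion in \cite{ER}.

We do not prove that symmetry and finite moments can be achieved
simultaneously, nor that $d\nu'/d\nu$ can be made bounded when $\nu$ is
discontinuous.
\end{remarks}

The paper is organized as follows. Section \ref{sec:back} collects
background. In Section \ref{sec:max} we prove a maximal inequality, and in
Section \ref{sec:basis} we derive from it a basis theorem which needs no
regularity of $\nu$. Section \ref{sec:abstract} proves Theorem
\ref{thm:abstract}, and Section \ref{sec:main} proves Theorems
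\ref{thm:stat} and \ref{thm:poisson}. Theorem \ref{thm:moment} is proved in
Section \ref{sec:moment}. We finish with examples in Section \ref{sec:ex}.

\section{Background on $\delta$-hyperbolic spaces}\label{sec:back}

We extend the Gromov product
$(x\cdot y)_p=\frac12(d(p,x)+d(p,y)-d(x,y))$ to $X\cup\pa X$ by taking the
infimum of lower limits over representing sequences. The extension is
invariant under isometries and lower semicontinuous. After enlarging
$\delta$, we have (see \cite[\S3.4]{DSU})
\begin{gather}
(x\cdot z)_p\ge\min\{(x\cdot y)_p,(y\cdot z)_p\}-\delta
\qquad(x,y,z\in X\cup\pa X),\label{eq:hyp}\\
0\le(x\cdot\xi)_p\le d(p,x),\qquad
|(x\cdot\xi)_p+(p\cdot\xi)_x-d(p,x)|\le\delta
\qquad(x\in X).\label{eq:base}
\end{gather}
We omit the subscript $o$, and write $\ga$ for $\ga o$ inside Gromov
products. The limit set $\La$ is Polish, and the sets
\[
V(\xi,t)=\{\eta\in\La:(\xi\cdot\eta)\ge t\}
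\]
form a neighborhood basis at $\xi$. The \emph{shadows} and the \emph{radial
limit set} are
\[
O_R(\ga)=\{\xi\in\La:(o\cdot\xi)_{\ga o}\le R\},\qquad
\La_r=\bigcup_R\La^R,\quad
\La^R=\bigcap_L\bigcup_{|\ga|\ge L}O_R(\ga).
\]
A quasi-invariant measure $\nu$ is \emph{$\alpha$-quasiconformal} if
\begin{equation}\label{eq:qc}
P_\ga(\xi):=\frac{d\ga\nu}{d\nu}(\xi)\asymp
e^{\alpha(2(\ga\cdot\xi)-|\ga|)},
\end{equation}
with constants independent of $\ga$ and $\xi$. It is \emph{conformal} if
equality holds. We write $\norm\cdot$ for the total variation norm, both on
$\ell^1(\Ga)$ and on measures. All functions are real valued.

\begin{lemma}\label{lem:atom}
Let $\sigma$ be a nonatomic probability measure on $\La$ and $\eps>0$.
There is an $R$ such that $\sigma\{\eta:(x\cdot\eta)>R\}<\eps$ for all
$x\in X\cup\pa X$. In particular, $\ga\sigma(O_R(\ga))>1-\eps$ for all
$\ga\in\Ga$.
\end{lemma}

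\begin{proof}
Otherwise there are sets $S_n=\{\eta:(x_n\cdot\eta)>n\}$ of measure at
least $\eps$. Some $\xi$ lies in infinitely many of them. For these $n$ we
have $S_n\subset V(\xi,n-\delta)$, so $\xi$ is an atom. For the last
assertion, note that
$\ga^{-1}O_R(\ga)=\{\eta:(\ga^{-1}\cdot\eta)\le R\}$.
\end{proof}

\begin{lemma}\label{lem:shape}
If $\xi\in O_R(\ga)$, then for almost every $\eta$,
\[
P_\ga(\eta)\asymp_R
\exp\bigl(-\alpha|\ga|+2\alpha\min\{|\ga|,(\xi\cdot\eta)\}\bigr).
\]
In particular, for each neighborhood $U$ of $\xi$ we have
$\norm{P_\ga\one_{\La\setminus U}}_\infty\to0$ as $|\ga|\to\infty$ with
$\xi\in O_R(\ga)$.
\end{lemma}

\begin{proof}
By \eqref{eq:base}, $(\ga\cdot\xi)\ge|\ga|-R-\delta$ and
$(\ga\cdot\eta)\le|\ga|$. Two applications of \eqref{eq:hyp} show that
$(\ga\cdot\eta)$ is within $R+2\delta$ of
$\min\{|\ga|,(\xi\cdot\eta)\}$.
\end{proof}

\begin{lemma}[Shadow Lemma]\label{lem:shadow}
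Let $\nu$ be radial. Then $\nu$ is nonatomic, and there is an $R_0$ such
that for all $R\ge R_0$ and all $\ga$,
\[
\ga\nu(O_R(\ga))\ge\tfrac12,\qquad
\nu(O_R(\ga))\asymp_R e^{-\alpha|\ga|}.
\]
If the action is proper, the shadows $O_R(\ga)$ with $n\le|\ga|<n+1$ have
multiplicity bounded independently of $n$, and
\begin{equation}\label{eq:growth}
\sum_{n\le|\ga|<n+1}e^{-\alpha|\ga|}\le C,\qquad
\#\{\ga:|\ga|\le r\}\le Ce^{\alpha r}.
\end{equation}
In that case $\Ga$ is of divergence type and $\alpha=\delta(\Ga)$.
\end{lemma}

\begin{proof}
On $O_R(\ga)$ we have $P_\ga\asymp_Re^{\alpha|\ga|}$. Since
$P_\ga(\xi)\nu(\{\xi\})\le1$, no radial point is an atom. Lemma
\ref{lem:atom} now gives both estimates for shadows. If $O_R(\ga)$ meets
$O_R(\ga')$ and $||\ga|-|\ga'||\le1$, then
$d(\ga o,\ga'o)\le2R+4\delta+1$ by \eqref{eq:hyp}. This bounds the
multiplicity, and \eqref{eq:growth} follows. Finally,
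$\sum e^{-\alpha|\ga|}=\infty$ by the Borel--Cantelli lemma.
\end{proof}

\section{A maximal inequality}\label{sec:max}

Let $m$ be a positive linear functional on $L^\infty(\nu)$. We write $m(A)$
for $m(\one_A)$, and we do not assume countable additivity. Put
\[
M_Rm(\xi)=\sup\{m(P_\ga):\xi\in O_R(\ga)\}.
\]
The measure $\nu$ need not be doubling. As is usual in that situation, we
compare $m$ on a ball with $\nu$ on a larger ball. The shape of $P_\ga$
makes this enlargement harmless.

\begin{lemma}\label{lem:max}
There is a constant $C_R$ such that $\nu\{M_Rm>t\}\le C_R\,m(1)/t$ for all
$m$ and all $t>0$.
\end{lemma}

\begin{proof}
Fix an integer $k\ge\delta$, and let $\xi\in O_R(\ga)$. By Lemma
\ref{lem:shape},
\[
P_\ga\asymp_R e^{-\alpha|\ga|}\sum_{0\le j\le|\ga|}e^{2\alpha j}
\one_{V(\xi,j)}
\asymp e^{-\alpha|\ga|}\sum_{0\le j\le|\ga|}e^{2\alpha j}
\one_{V(\xi,j-k)},
\]
where $j$ runs over integers. Apply $m$ to the first sum and $\nu$ to the
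second. Since $\nu(P_\ga)=1$, the inequality $m(P_\ga)>t$ forces
\begin{equation}\label{eq:heavy}
m(V(\xi,j))>C_R^{-1}t\,\nu(V(\xi,j-k))
\end{equation}
for some $j\ge0$.

Consider the sets $V(\xi,j)$ satisfying \eqref{eq:heavy}. For
$j=0,1,\dots$ in turn, choose a maximal family of those of index $j$ which
are disjoint from each other and from the ones already chosen. The chosen
sets $V(\xi_i,j_i)$ are countable in number, since they are disjoint and
have positive $m$-mass. Any $V(\xi,j)$ satisfying \eqref{eq:heavy} meets a
chosen set with $j_i\le j$, and then $\xi\in V(\xi_i,j_i-k)$ by
\eqref{eq:hyp}. Therefore
\[
\nu\{M_Rm>t\}\le\sum_i\nu(V(\xi_i,j_i-k))
\le\frac{C_R}t\sum_im(V(\xi_i,j_i))\le\frac{C_R}t\,m(1).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:fatou}
Let $u\in L^1(\nu)$ and $R>0$. For almost every $\xi\in\La^R$, we have
$\ga\nu(u)\to u(\xi)$ as $|\ga|\to\infty$ with $\xi\in O_R(\ga)$. In
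particular, a radial measure is SAT.
\end{corollary}

\begin{proof}
For bounded continuous $u$ this follows from Lemma \ref{lem:shape}. In
general write $u=u_1+u_2$, with $u_1$ bounded and continuous and
$\norm{u_2}_1$ small. Then
$\limsup|\ga\nu(u)-u(\xi)|\le M_R(|u_2|\nu)(\xi)+|u_2(\xi)|$, which is
small in measure by Lemma \ref{lem:max}. For SAT take $u=\one_A$.
\end{proof}

\begin{proposition}\label{prop:symsat}
If the action is proper and $\nu$ is radial, then $(\La,\nu)$ is
symmetrically SAT.
\end{proposition}

\begin{proof}
Let $\nu(A)>0$ and $\eps>0$. As $\nu$ is nonatomic, there is a $D$ such
that $\{(\zeta,\xi)\in A^2:(\zeta\cdot\xi)\le D\}$ has positive
$\nu\otimes\nu$-measure. Put $R=D+\delta$. Let $A_L$ be the set of
$\xi\in A$ such that $\ga\nu(A)>1-\eps$ whenever $|\ga|\ge L$ and
$\xi\in O_R(\ga)$. By Corollary \ref{cor:fatou}, the sets $A_L$ increase to
$A$ modulo a null set. So we can fix $L$ such that
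\[
W=\{(\zeta,\xi)\in A_L^2:(\zeta\cdot\xi)\le D\}
\]
has positive measure.

If $\xi$ is radial, then $P_\ga(\xi)\ge c_\xi e^{\alpha|\ga|}$ for
infinitely many $\ga$. On the other hand
$P_\ga(\zeta)\ge ce^{-\alpha|\ga|}$ for all $\ga$. Hence
\[
\sum_\ga(\nu\otimes\nu)(\ga^{-1}W)
=\int_W\sum_\ga P_\ga(\zeta)P_\ga(\xi)\,d\nu(\zeta)\,d\nu(\xi)=\infty.
\]
Thus the sets $\ga^{-1}W$ have unbounded multiplicity. By properness,
$W\cap\ga W\ne\emptyset$ for some $\ga$ with $|\ga|\ge L$.

A pair $(\zeta,\xi)\in W\cap\ga W$ satisfies
$(\zeta\cdot\xi)_{\ga o}\le D$. By \eqref{eq:hyp} at the point $\ga o$, one
of $\zeta,\xi$ lies in $O_R(\ga)$. Both lie in $A_L$, so
$\ga\nu(A)>1-\eps$. Since $W\cap\ga^{-1}W\ne\emptyset$ as well, the same
holds for $\ga^{-1}$.
\end{proof}

\section{Basis}\label{sec:basis}

In this section $\nu$ is radial and continuous. We fix an invariant conull
Borel set $B\subset\operatorname{supp}\nu$ on which all the $P_\ga$ are
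continuous. The scheme of repeatedly subtracting positive combinations of
the $P_\ga$ is that of \cite{CM1}. We produce each combination by duality,
as was done for the Poisson kernel of the disk in \cite{BW}; see also
\cite{HL}.

\begin{theorem}\label{thm:basis}
Let $f\in L^1(\nu)$ be lower semicontinuous on $B$ and uniformly positive.
Then $f=\sum_\ga b(\ga)P_\ga$ almost everywhere, for some
$b\in\ell^1(\Ga)$ with $b(\ga)>0$ for all $\ga$. If the action is proper,
$b$ can be taken symmetric.
\end{theorem}

\begin{proof}
Put $Q_\ga=P_\ga$, or $Q_\ga=\frac12(P_\ga+P_{\ga^{-1}})$ in the proper
case. Let $R=R_0$ and $K=3C_R$, with the constants of Lemmas
\ref{lem:shadow} and \ref{lem:max}. The main step is the following claim.

\smallskip
\emph{If $f$ is also bounded and $\nu(f)=1$, then some finite convex
combination of the $Q_\ga$ is at most $Kf$ almost everywhere.}
\smallskip

Suppose not. Then the convex hull of the $Q_\ga$ is disjoint from the open
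convex set $\{u:\esssup(u-Kf)<0\}$ in $L^\infty(\nu)$. Let $m\neq0$ be a
separating functional. It is bounded above on that open set, so it is
positive. Hence $m(f)>0$, and after normalizing we have
\begin{equation}\label{eq:sep}
m(f)=1,\qquad m(Q_\ga)\ge K\quad\text{for all }\ga.
\end{equation}
Put
\[
M(\xi)=\lim_{L\to\infty}\ \sup\{m(P_\ga):|\ga|\ge L,\ \xi\in O_R(\ga)\},
\]
where the supremum of the empty set is $0$.

We show that $\{M\le2C_R\}$ has positive measure. For $t>0$ the set
$U_t=\{f>t\}$ is open in $B$. Let $m_t(u)=m(u\one_{U_t})$. By Lemma
\ref{lem:shape}, $M\le M_Rm_t$ on $U_t$. So if $M>2C_R$ almost everywhere,
Lemma \ref{lem:max} gives $\nu(U_t)\le m(U_t)/2$ for all $t$. Now
$h\sum_{k\ge1}\one_{U_{kh}}$ is at most $f$, and it tends uniformly to $f$
as $h\to0$. We obtain $\nu(f)\le m(f)/2$, which is false.

Consequently there are an $L$ and a set $A$ of positive measure such that
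$m(P_\ga)<K$ whenever $|\ga|\ge L$ and $O_R(\ga)$ meets $A$. The functions
$P_\ga$ with $|\ga|<L$ are uniformly bounded. Shrinking $A$, we may
therefore assume that $\ga\nu(A)<\frac12$ when $|\ga|<L$.

By Corollary \ref{cor:fatou} there is a $\ga$ with $\ga\nu(A)>\frac12$.
Then $|\ga|\ge L$, and $A$ meets $O_R(\ga)$ by Lemma \ref{lem:shadow}. So
$m(P_\ga)<K$. In the proper case, Proposition \ref{prop:symsat} lets us
choose $\ga$ so that this also holds for $\ga^{-1}$. In both cases
$m(Q_\ga)<K$, contradicting \eqref{eq:sep}. The claim follows.

Now let $f$ be as in the theorem. Choose a symmetric, everywhere positive
$b_0$ with $\sum b_0(\ga)\norm{P_\ga}_\infty\le\frac12\inf f$, and put
$f_0=f-\sum b_0(\ga)P_\ga$. Suppose that $f_n$ is lower semicontinuous and
has positive essential infimum. Apply the claim to a multiple of a
truncation $\min\{f_n,N\}$ which has at least half the integral of $f_n$.
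We obtain a finite nonnegative combination $u_n$ of the $Q_\ga$ with
$u_n\le f_n$ and $\nu(u_n)\ge\nu(f_n)/2K$. Then $f_{n+1}=f_n-u_n/2$ is
again lower semicontinuous with positive essential infimum, and
$\nu(f_{n+1})\le(1-\frac1{4K})\nu(f_n)$. Hence $f_0=\frac12\sum u_n$ in
$L^1$.
\end{proof}

\section{Poisson boundaries of amenable actions}\label{sec:abstract}

In this section $(B,\nu)$ is any standard nonsingular $\Ga$-space and
$P_\ga=d\ga\nu/d\nu$. Let $\mathcal P$ be the set of probability measures
absolutely continuous with respect to $\nu$. We use Zimmer amenability in
the equivalent form of Reiter's condition \cite{ADR}: there are measurable
maps $\la_n:B\to\Prob(\Ga)$, written $\xi\mapsto\la_n^\xi$, such that
\[
\int\norm{g\la_n^\xi-\la_n^{g\xi}}\,d\nu(\xi)\to0
\qquad\text{for every }g\in\Ga.
\]

To obtain $\nu'=\nu$ we will use the following exactness condition.
\begin{enumerate}
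\item[(E)] $B$ is a separable metric space on which $\Ga$ acts by
homeomorphisms, and each $P_\ga$ is bounded and continuous. Moreover, if
$\sigma,\rho\in\mathcal P$ have continuous densities bounded away from $0$
and $\infty$, then $b*\sigma=\rho$ for some $b\in\Prob(\Ga)$ of full
support.
\end{enumerate}
By the \emph{symmetric case} we mean that the action is symmetrically SAT
and that, whenever (E) is assumed, it holds with $b$ symmetric.

\begin{lemma}\label{lem:HB}
Let the action be SAT, $\sigma,\rho\in\mathcal P$ and $\eps>0$. There is a
$b\in\Prob(\Ga)$ of full support with $\norm{b*\sigma-\rho}<\eps$. In the
symmetric case $b$ can be taken symmetric.
\end{lemma}

\begin{proof}
If $\ga_n\nu(A)\to1$, then $\ga_n\sigma(A)\to1$ by absolute continuity.
Hence $\sup_\ga\ga\sigma(u)=\esssup u\ge\rho(u)$ for all
$u\in L^\infty(\nu)$. In the symmetric case the same holds with
$\frac12(\ga\sigma+\ga^{-1}\sigma)$ in place of $\ga\sigma$. By the
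Hahn--Banach theorem, $\rho$ lies in the closed convex hull of these
measures. A small symmetric perturbation gives full support.
\end{proof}

We always have $\norm{a*\nu}\le\norm a$ for $a\in\ell^1(\Ga)$. The next
proposition provides measures which almost fix $\nu$ and which produce
almost all the cancellation that $\nu$ produces.

\begin{proposition}\label{prop:key}
Let the action be amenable and SAT. Let $\sigma\in\mathcal P$, let
$S\subset\ell^1(\Ga)$ be finite, and let $\eps>0$. There is a
$\mu\in\Prob(\Ga)$ of full support such that
\[
\norm{\mu*\sigma-\nu}\le\eps,\qquad
\norm{a*\mu}\le\norm{a*\nu}+\eps\quad(a\in S).
\]
If {\rm(E)} holds and $\sigma=\nu$, we can arrange $\mu*\nu=\nu$. In the
symmetric case $\mu$ can be taken symmetric.
\end{proposition}

\begin{proof}
It suffices to prove this with $\eps$ replaced by a fixed multiple of
itself, so we may assume $\eps<\frac12$.

\emph{Step 1.} We construct a finitely supported $\theta\in\Prob(\Ga)$ with
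\begin{equation}\label{eq:theta}
\norm{\theta*\nu-\nu}\le\eps,\qquad
\norm{a*\theta}\le\norm{a*\nu}+\eps\quad(a\in S),
\end{equation}
and such that, under (E), also $\theta*\nu\le(1+\eps)\nu$.

For a measurable $\la:B\to\Prob(\Ga)$ put
\[
\Delta(\la)=\max_{a\in S}\sum_g|a(g)|
\int\norm{g\la^\xi-\la^{g\xi}}\,d\nu(\xi).
\]
Since $\sum_ga(g)\int\la^{g\xi}d\nu=\int\la^\xi\,d(a*\nu)$, we have
\begin{equation}\label{eq:avg}
\Bigl\lVert a*\int\la^\xi d\nu\Bigr\rVert\le\norm{a*\nu}+\Delta(\la)
\qquad(a\in S).
\end{equation}
Amenability gives a $\la$ with $\Delta(\la)<\eps/2$. The quantity $\Delta$
is continuous under convergence in measure. We may therefore assume that
all $\la^\xi$ are supported in one finite set $F$ and, under (E), that
$\la$ is continuous.

For $\ga\in F$ let $f_\ga(\eta)=\la^{\ga\eta}(\ga)P_{\ga^{-1}}(\eta)$. Then
$\ga(f_\ga\nu)$ has density $\xi\mapsto\la^\xi(\ga)$, so
\begin{equation}\label{eq:sum}
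\sum_{\ga\in F}\ga(f_\ga\nu)=\nu.
\end{equation}
Below, $\approx$ means that the densities can be made as close as we wish
in $L^1$, or in $L^\infty$ under (E). The action of each $\ga$ is
continuous for the relevant norm.

Choose finitely many functions $\phi_i\ge0$ with $\sum\phi_i=1$ and
$\nu(\phi_i)>0$ such that
\[
\sum_i\frac{\nu(f_\ga\phi_i)}{\nu(\phi_i)}\,\phi_i\approx f_\ga
\qquad(\ga\in F).
\]
In general we use the indicators of a fine partition. Under (E) the $f_\ga$
are bounded and continuous, and we use a continuous partition of unity such
that each $f_\ga$ has small oscillation on each set $\{\phi_i>0\}$. Next
choose $b_i\in\Prob(\Ga)$ with $b_i*\nu\approx\phi_i\nu/\nu(\phi_i)$. This
is possible by Lemma \ref{lem:HB}, or by (E) applied to the normalization
of $(\phi_i+t)\nu$ with $t>0$ small. Define
\[
\beta^\eta=\sum_i\phi_i(\eta)b_i,\qquad
\tilde\la^\xi=\sum_\ga\la^\xi(\ga)\,\ga\beta^{\ga^{-1}\xi},\qquad
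\tilde\theta=\int\tilde\la^\xi\,d\nu(\xi).
\]
A change of the summation variable gives
\[
g\tilde\la^\xi-\tilde\la^{g\xi}
=\sum_\ga(g\la^\xi-\la^{g\xi})(\ga)\;\ga\beta^{\ga^{-1}g\xi}.
\]
Thus $\Delta(\tilde\la)\le\Delta(\la)$, and \eqref{eq:avg} gives
$\norm{a*\tilde\theta}\le\norm{a*\nu}+\eps/2$ for $a\in S$. On the other
hand $\tilde\theta=\sum_{\ga,i}\nu(f_\ga\phi_i)\,\ga b_i$, so
$\tilde\theta*\nu\approx\nu$ by \eqref{eq:sum}. We let $\theta$ be the
normalized restriction of $\tilde\theta$ to a sufficiently large finite
set.

\emph{Step 2.} By Lemma \ref{lem:HB} choose $b$ with
$\norm{b*(\check\theta*\sigma)-\nu}<\eps$, and put
$\mu=\theta*b*\check\theta$. This measure has full support, and it is
symmetric if $b$ is. By \eqref{eq:theta},
$\norm{\mu*\sigma-\nu}\le2\eps$. Also
$\norm{a*\mu}\le\norm{a*\theta}\le\norm{a*\nu}+\eps$ for $a\in S$.

Suppose that (E) holds and $\sigma=\nu$. Each $P_\ga$ is bounded away from
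$0$, because $1/P_\ga=P_{\ga^{-1}}\circ\ga^{-1}$. As $\theta$ is finitely
supported, (E) lets us choose $b$ with $b*\check\theta*\nu=\nu$. Then
$\mu*\nu=\theta*\nu$. The measure $\nu-(1-2\eps)\theta*\nu$ has mass
$2\eps$, and its density is continuous and lies in $[\eps,1]$. By (E) it
equals $2\eps\,b'*\nu$ for some $b'\in\Prob(\Ga)$, symmetric in the
symmetric case. We replace $\mu$ by $(1-2\eps)\mu+2\eps b'$. This measure
fixes $\nu$ and is within $4\eps$ of $\mu$.
\end{proof}

We now mix such measures with rapidly decreasing weights, as in
\cite{KV,Ros}; see \cite{Wil} for the formulation in terms of $\ell^1$
norms. The additional point here is that the stationary measure is allowed
to move during the construction.

\begin{theorem}\label{thm:build}
Let the action be SAT and $\eps>0$. There are a $\mu$ of full support and a
$\mu$-stationary probability measure $\nu'$, equivalent to $\nu$, with
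$\norm{\nu'-\nu}\le\eps$. If the action is amenable, they can be chosen so
that $(B,\nu')$ is the Poisson boundary. In addition, we can take
$\nu'=\nu$ under {\rm(E)}, and $\mu$ symmetric in the symmetric case.
\end{theorem}

\begin{proof}
Put $s_k=1/(k+1)!$ and $t_k=s_{k-1}-s_k=ks_k$. We choose
$\mu_1,\mu_2,\ldots\in\Prob(\Ga)$ inductively, and write
\[
\mu^{(k)}=\sum_{j=1}^kt_j\mu_j,\qquad
\pi_k=s_k\sum_{n\ge0}(\mu^{(k)})^{*n},\qquad\nu_k=\pi_k*\nu.
\]
Since $\norm{\mu^{(k)}}=1-s_k$, each $\pi_k$ is a probability measure. We
have $\pi_0=\delta_e$, $\nu_0=\nu$ and
\begin{equation}\label{eq:resolvent}
(\delta_e-\mu^{(k)})*\nu_k=s_k\nu.
\end{equation}
Fix a dense sequence $(a_i)$ in $\ell^1(\Ga)$. Choose $\mu_k$ of full
support, symmetric in the symmetric case, such that
\begin{equation}\label{eq:choice1}
\norm{\mu_k*\nu_{k-1}-\nu}\le\eps2^{-k}/k
\end{equation}
and, if the action is amenable,
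\begin{equation}\label{eq:choice2}
\norm{a_i*\pi_{k-1}*\mu_k}\le\norm{a_i*\nu_{k-1}}+1/k\qquad(i\le k).
\end{equation}
This is possible by Lemma \ref{lem:HB} and Proposition \ref{prop:key}.
Under (E) we require $\mu_k*\nu=\nu$, so that $\nu_k=\nu$ for all $k$. Let
$\mu=\sum t_k\mu_k$.

Subtracting two consecutive instances of \eqref{eq:resolvent} gives
\[
(\delta_e-\mu^{(k)})*(\nu_k-\nu_{k-1})=t_k(\mu_k*\nu_{k-1}-\nu).
\]
Convolving on the left with $\pi_k/s_k$ and using \eqref{eq:choice1}, we
get $\norm{\nu_k-\nu_{k-1}}\le\eps2^{-k}$. So $\nu_k$ converges in norm to
some $\nu'\in\mathcal P$ with $\norm{\nu'-\nu}\le\eps$. By
\eqref{eq:resolvent}, $\mu*\nu'=\nu'$. If $\nu'(A)=0$, then
$\ga\nu'(A)=0$ for all $\ga$, since $\mu$ has full support. Then
$\nu(A)=0$ by SAT. Thus $\nu'$ is equivalent to $\nu$.

Suppose now that the action is amenable. The map $f\mapsto h_f$, defined
with $\nu'$, is isometric by SAT. We must show that it is onto. Let $h$ be
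bounded and $\mu$-harmonic, and write $\langle a,h\rangle=\sum a(g)h(g)$.
Then $\langle a*\mu,h\rangle=\langle a,h\rangle$ for all
$a\in\ell^1(\Ga)$. Write $\mu=\mu^{(k)}+s_k\tau_k$, so that
$\norm{\tau_k-\mu_{k+1}}\le2/(k+2)$. Applying harmonicity to $a*\pi_k$
gives
\[
s_k\langle a,h\rangle
=\langle a*\pi_k*(\delta_e-\mu^{(k)}),h\rangle
=s_k\langle a*\pi_k*\tau_k,h\rangle.
\]
Take $a=a_i$ and let $k\to\infty$. By \eqref{eq:choice2},
\[
|\langle a,h\rangle|\le\norm h_\infty\norm{a*\nu'}.
\]
By density this holds for all $a\in\ell^1(\Ga)$. Therefore
$a*\nu'\mapsto\langle a,h\rangle$ is a well defined bounded functional on a
subspace of $L^1(\nu')$. It extends to some $f\in L^\infty(\nu')$, and
taking $a=\delta_g$ gives $h=h_f$.
\end{proof}

\begin{lemma}\label{lem:nec}
Let $\mu$ be nondegenerate. Every $\mu$-boundary $(B,\nu)$ is SAT. If $\mu$
is symmetric, it is symmetrically SAT.
\end{lemma}

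\begin{proof}
Let $\nu(A)>0$ and $0<\eps<1$. Let $E$ be the event that the boundary point
of the walk lies in $A$, and let $E_n=\{w_n\nu(A)>1-\eps\}$. Since
$w_n\nu(A)=\PP(E\mid g_1,\dots,g_n)$, we have $\PP(E_n\triangle E)\to0$.
This gives SAT.

If $\mu$ is symmetric, then $(g_{2k}^{-1},\dots,g_1^{-1})$ has the same law
as $(g_1,\dots,g_{2k})$. Let $E'_k$ and $E'_{2k}$ be the corresponding
events for this reversed sequence. The events $E_k$ and $E_k'$ are
independent, so
\[
\PP(E_{2k}\cap E'_{2k})\ge\PP(E_k)^2-2\PP(E_k\triangle E_{2k})
\longrightarrow\nu(A)^2>0.
\]
On $E_{2k}\cap E_{2k}'$, both $w_{2k}\nu(A)$ and $w_{2k}^{-1}\nu(A)$ exceed
$1-\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
Sufficiency is Theorem \ref{thm:build}. Necessity follows from Lemma
\ref{lem:nec} and Zimmer's theorem \cite{Zim} that the action on a Poisson
boundary is amenable.
\end{proof}

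\section{Quasiconformal measures as Poisson boundaries}\label{sec:main}

We return to the hyperbolic setting. The next proposition is a variant of
the averaging argument in \cite{Kai04}. The radial condition takes the
place of any assumption on the geometry of $X$.

\begin{proposition}\label{prop:amen}
If the action on $X$ is proper and $\nu$ is radial, then the action on
$(\La,\nu)$ is amenable.
\end{proposition}

\begin{proof}
Fix $R,s>0$ and $0<L<L'$. Put
\[
\psi(t)=e^{-s\operatorname{dist}(t,[L,L'])},\qquad
\kappa(\ga,\xi)=\min\{|x|:x\in\Ga,\ (xo\cdot\xi)_{\ga o}\le R\}.
\]
The element $x=\ga$ is admissible, and
$|\kappa(g\ga,g\xi)-\kappa(\ga,\xi)|\le|g|$. Suppose that
$\xi\notin O_{R+\delta}(\ga)$ and that $x$ is admissible. Then
\eqref{eq:hyp} gives $R+\delta\ge(xo\cdot o)_{\ga o}\ge|\ga|-|x|$. Hence
\begin{equation}\label{eq:kappa}
\kappa(\ga,\xi)\ge|\ga|-R-\delta\qquad
\text{if }\xi\notin O_{R+\delta}(\ga).
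\end{equation}
Define
\[
u^\xi(\ga)=\psi(|\ga|)\,e^{-s\kappa(\ga,\xi)}\,
\one_{O_{R+\delta}(\ga)}(\xi).
\]
Then $u^\xi(e)>0$, and $u^\xi$ is summable by the multiplicity bound of
Lemma \ref{lem:shadow}. Put $\la^\xi=u^\xi/\norm{u^\xi}$.

Fix $g\in\Ga$, and compare $u^\xi(\ga)$ with $u^{g\xi}(g\ga)$. If both are
nonzero, they differ by at most $(e^{2s|g|}-1)u^\xi(\ga)$. If only the
first is nonzero, then \eqref{eq:kappa} for $(g\ga,g\xi)$ gives
$\kappa(\ga,\xi)\ge|\ga|-2|g|-R-\delta$. In that case
\[
u^\xi(\ga)\le C\psi(|\ga|)e^{-s|\ga|}\le Ce^{-s\max\{L,|\ga|\}},
\]
where $C$ depends only on $g,R,s$. The remaining case is symmetric. Summing
with the multiplicity bound, we obtain
\[
\norm{gu^\xi-u^{g\xi}}\le(e^{2s|g|}-1)\norm{u^\xi}+C(L+1)e^{-sL}.
\]
On the set $A=\bigcup_{L\le|\ga|\le L'}O_R(\ga)$ we have
$\norm{u^\xi}\ge1$. Therefore
\[
\int\norm{g\la^\xi-\la^{g\xi}}\,d\nu
\le2(e^{2s|g|}-1)+2C(L+1)e^{-sL}+2\nu(\La\setminus A).
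\]
Given finitely many $g$, choose $R$ with $\nu(\La^R)$ close to $1$, then
$s$ small, then $L$ large, and finally $L'$ large. The right side becomes
as small as we wish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stat}]
If $\nu$ is radial, then (b) follows from Corollary \ref{cor:fatou} and
Theorem \ref{thm:build}. The assertions about continuous $\nu$ follow from
Theorem \ref{thm:basis}.

Conversely, let $\mu$ and $\nu'$ be as in (b). We first show that $\nu'$ is
nonatomic. Otherwise, by stationarity, the atoms of maximal mass form a
finite invariant set. Let $\xi$ be one of them. Its stabilizer $\Ga_0$ has
finite index, and $P_\ga(\xi)=1$ for $\ga\in\Ga_0$. By \eqref{eq:qc},
$(\ga\cdot\xi)\ge|\ga|/2-C$ on $\Ga_0$. So the limit set of $\Ga_0$, which
is $\La$, is contained in $\{\xi\}$. This is a contradiction.

Given $\eps>0$, choose $R$ for $\nu'$ as in Lemma \ref{lem:atom}. Almost
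surely the increments of the walk contain blocks of arbitrarily large
displacement, so $|w_n|$ is unbounded. Let $T$ be the first time at which
$|w_n|\ge L$, and let $A_L=\bigcup_{|\ga|\ge L}O_R(\ga)$. Optional stopping
for the bounded martingale $w_n\nu'(A_L)$ gives
\[
\nu'(A_L)=\mathbb E\,w_T\nu'(A_L)\ge\mathbb E\,w_T\nu'(O_R(w_T))\ge1-\eps.
\]
Letting $L\to\infty$ and then $\eps\to0$, we obtain (a).

Finally, by the martingale convergence theorem, $w_n\nu'$ almost surely
converges weakly to a probability measure. Along a subsequence we have
$|w_n|\to\infty$. Then the diameter of $O_R(w_n)$ tends to $0$, while its
$w_n\nu'$-measure is at least $1-\eps$. So the limit has an atom of mass at
least $1-\eps$ for every $\eps$, and it is a Dirac mass.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
Clearly (c) implies (b). If $\nu$ is radial, the action on $(\La,\nu)$ is
symmetrically SAT and amenable, by Propositions \ref{prop:symsat} and
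\ref{prop:amen}. So Theorem \ref{thm:build} gives (c), with $\nu'$ as close
to $\nu$ as we wish.

Let $\nu$ be continuous, and let $B$ be as in Section \ref{sec:basis}. Any
$\sigma$ as in (E) is again a radial continuous quasiconformal measure.
Theorem \ref{thm:basis}, applied to $\sigma$ and $f=d\rho/d\sigma$, shows
that (E) holds with $b$ symmetric. Hence we can take $\nu'=\nu$.
\end{proof}

\section{Existence of moments}\label{sec:moment}

In this section $X$ is a proper CAT$(-1)$ space, the action is proper, and
$\nu$ is conformal and radial. The Gromov product is now continuous, and
\eqref{eq:base} holds with $\delta=0$. On $X\cup\pa X$ we have \cite{NS}
\begin{equation}\label{eq:strong}
e^{-(x\cdot z)}\le e^{-(x\cdot y)}+e^{-(y\cdot z)}.
\end{equation}
Since $(\ga\cdot\xi)\le|\ga|$, it follows that
\begin{equation}\label{eq:lip}
|\log P_\ga(\xi)-\log P_\ga(\eta)|\le2\alpha\,e^{|\ga|-(\xi\cdot\eta)}.
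\end{equation}
Let $t\mapsto\xi_t$ be the ray from $o$ to $\xi$, and put
$D_\xi(t)=d(\xi_t,\Ga o)$. By thinness of triangles, the rays to $\xi$ and
$\eta$ stay uniformly close until time $(\xi\cdot\eta)$. Also, for $x\in X$
and $t\ge0$,
\begin{equation}\label{eq:proj}
d(x,\xi_{(x\cdot\xi)})-C\le(o\cdot\xi)_x\le d(x,\xi_t).
\end{equation}

Parametrize geodesic lines $v$ by their endpoints $v^-,v^+$ and a time
coordinate. The measure
$d\tilde m=e^{2\alpha(v^-\cdot v^+)}d\nu(v^-)\,d\nu(v^+)\,dt$ descends to
the \emph{Bowen--Margulis--Sullivan measure} $m$ on the quotient by $\Ga$.
Since $\nu$ is radial, the geodesic flow is conservative and ergodic for
$m$ \cite[Th\'eor\`eme 1.7]{Rob}.

Let $K_r$ be the closed ball of radius $r$ about $o$. Let $\Ga_r$ be the
set of $\ga$ for which some geodesic segment from $K_r$ to $\ga K_r$ meets
$\Ga K_r$ only in $K_r\cup\ga K_r$. The critical exponent $\delta(\Ga_r)$
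is nonincreasing in $r$. The group is \emph{strongly positively recurrent}
if $\delta(\Ga_r)<\delta(\Ga)$ for some $r$, and hence for all large $r$
\cite{ST,CDST}. Recall that $\delta(\Ga)=\alpha$.

\subsection{A quantitative basis theorem}
Fix $R>0$. Call an integer $n\ge0$ \emph{good} for $\xi$ if
\[
D_\xi(n-t)\le R+t/2\qquad\text{for all }0\le t\le n.
\]
Let $N_\xi(n)$ be the number of good integers in $[0,n)$. The following
construction controls Lipschitz constants while the scale grows linearly,
as in \cite[Appendix]{LNP}. Eskin and Rafi \cite{ER} also work only at
times with a well behaved past.

\begin{proposition}\label{prop:quant}
Suppose that $N_\xi(n)\to\infty$ almost everywhere. Then there are $q<1$
and a $\mu$ of full support such that $\mu*\nu=\nu$ and
\[
\mu\{\ga:|\ga|\ge n+R\}\le Ce^{-n}+\int q^{N_\xi(n)}\,d\nu(\xi)
\qquad(n\ge0).
\]
\end{proposition}

\begin{proof}
Constants may depend on $R$. Let $G_n$ be the set of $\ga$ such that
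$d(\ga o,\xi_n)\le R$ for some $\xi\in\La$ for which $n$ is good. For each
$\ga\in G_n$ fix such a point, and call it $\xi^\ga$. For $\eta\in\La$ put
\[
j(\ga,\eta)=\lceil\max\{0,n-(\xi^\ga\cdot\eta)\}\rceil.
\]
We claim that
\begin{equation}\label{eq:count}
e^{-\alpha n}P_\ga(\eta)\asymp e^{-2\alpha j(\ga,\eta)},\qquad
\#\{\ga\in G_n:j(\ga,\eta)=j\}\le Ce^{3\alpha j/2}.
\end{equation}
The first estimate is Lemma \ref{lem:shape}. If $j(\ga,\eta)=j$, the rays
to $\xi^\ga$ and $\eta$ are close at time $n-j$. So
$d(\ga o,\eta_{n-j})\le j+C$, and goodness gives
$D_\eta(n-j)\le j/2+C$. Thus all these points $\ga o$ lie within $3j/2+C$
of a single orbit point, and \eqref{eq:growth} gives the second estimate.

Let $\omega(t)=e^t$ for $t\le0$ and $\omega(t)=1+t$ for $t\ge0$. Then
$\omega(t+1)-\omega(t)\ge\min\{1,e^t\}$. We construct functions
$0<f_n\le1$ on $\La$ satisfying
\begin{equation}\label{eq:ind}
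|\log f_n(\xi)-\log f_n(\eta)|\le\tfrac\alpha4\,
\omega\bigl(n-(\xi\cdot\eta)\bigr)\qquad(\xi\ne\eta).
\end{equation}
Put $b(\ga)=\eps_0e^{-(2\alpha+2)|\ga|}$ and $f_0=1-\sum b(\ga)P_\ga$. By
\eqref{eq:lip} and \eqref{eq:growth}, $f_0$ has the required properties
when $\eps_0$ is small. Given $f_n$, put
\[
f_{n+1}=f_n-\eps e^{-\alpha n}\sum_{\ga\in G_n}f_n(\xi^\ga)P_\ga
=:(1-u_n)f_n.
\]
By \eqref{eq:ind}, $f_n(\xi^\ga)/f_n(\eta)\le Ce^{\alpha j(\ga,\eta)/4}$.
Hence \eqref{eq:count} gives
\[
0\le u_n\le C\eps\sum_{j\ge0}e^{3\alpha j/2-2\alpha j+\alpha j/4}\le C\eps.
\]
The function $u_n$ is a sum of positive multiples of the functions
$P_\ga/f_n$, with $|\ga|\le n+R$. If $(\xi\cdot\eta)\ge n$, then by
\eqref{eq:lip} and \eqref{eq:ind} the logarithm of each term varies by at
most $Ce^{n-(\xi\cdot\eta)}$ between $\xi$ and $\eta$. So for all
$\xi,\eta$,
\[
|u_n(\xi)-u_n(\eta)|\le C\eps\min\{1,e^{n-(\xi\cdot\eta)}\}.
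\]
The constants do not depend on $n$ or $\eps$. For a fixed small $\eps$ we
conclude that $f_{n+1}>0$ and that \eqref{eq:ind} holds for $n+1$.

If $n$ is good for $\eta$, there is a $\ga\in G_n$ with
$d(\ga o,\eta_n)\le R$. Then $j(\ga,\eta)\le C$, so $u_n(\eta)\ge c\eps$.
Thus $f_n(\eta)\le q^{N_\eta(n)}$ with $q=1-c\eps$, and $f_n\to0$ in $L^1$.
Therefore
\[
\mu=b+\eps\sum_{n\ge0}e^{-\alpha n}\sum_{\ga\in G_n}f_n(\xi^\ga)\,\delta_\ga
\]
satisfies $\sum\mu(\ga)P_\ga=1$. The terms of index less than $n$ are
supported where $|\ga|<n+R$. Those of index at least $n$ have total mass
$\nu(f_n)$. Finally, $b\{|\ga|\ge n\}\le Ce^{-n}$.
\end{proof}

\subsection{The first moment}
For a geodesic line $v$ put $D_v(t)=d(v(t),\Ga o)$. By convexity of the
distance,
\begin{equation}\label{eq:convex}
|D_v(\pm t)-D_{v^\pm}(t)|\le d(o,v(0))\qquad(t\ge0).
\end{equation}
By Lemma \ref{lem:atom}, there is an $R_1$ with the following property. For
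every $\xi$, the set of $\zeta$ such that the line $(\zeta,\xi)$ spends at
least unit time in $K_{R_1}$ has $\nu$-measure at least $\frac12$. So if
$\nu(Y)\ge\frac34$ and
\[
W_Y=\{v:v(0)\in K_{R_1},\ v^-\in Y\},
\]
then the image of $\tilde m|_{W_Y}$ under $v\mapsto v^+$ is at least
$c\nu$. Moreover $\tilde m(W_Y)<\infty$, and the image of $\tilde m|_{W_Y}$
in the quotient is at most $Cm$.

We also note the following. The group $\Ga$ contains a nonabelian free
group. Replacing a nondegenerate $\mu$ by $\frac12(\mu+\delta_e)$ affects
neither stationarity nor the finiteness of moments. By Kesten's criterion,
convolution by the new measure has norm $\varrho<1$ on $\ell^2(\Ga)$. In
the proofs of necessity we may therefore assume that
\begin{equation}\label{eq:kesten}
\mu^{*n}(\ga)\le\varrho^n\qquad\text{for all $n$ and $\ga$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:moment}(1)]
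Suppose that $m$ is finite. Birkhoff's theorem, applied to the bounded
function $D_v(1)-D_v(0)$, shows that $D_v(t)/t$ converges almost
everywhere. The limit is $0$ by recurrence. So $D_\zeta(t)=o(t)$ for
$\nu$-almost every $\zeta$. Choose $R_2$ such that
\[
Y=\{\zeta:D_\zeta(t)\le R_2+t/2\text{ for all }t\ge0\}
\]
has measure at least $\frac34$. In the quotient, let
\[
Z=\{v:D_v(-t)\le R_1+R_2+t/2\text{ for all }t\ge0\}.
\]
By \eqref{eq:convex}, $Z$ contains the image of $W_Y$.

For $v\in Z$, let $0=r_0<r_1<\cdots$ be the times at which the orbit of $v$
under the time one map visits $Z$. By Kac's lemma,
$\int_Z(r_{k+1}-r_k)\,dm\le\norm m$. Take $R=2R_1+R_2$. If $v\in W_Y$, then
every $r_k(v)$ is good for $v^+$, by \eqref{eq:convex}. Hence for every
$q<1$,
\[
\sum_{n\ge1}\int q^{N_\xi(n)}d\nu
\le C\int_Z\sum_{k\ge0}q^{k+1}(r_{k+1}-r_k)\,dm<\infty.
\]
Proposition \ref{prop:quant} now gives a $\mu$ with finite first moment.

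Conversely, suppose that $\mu*\nu=\nu$ and
$\ell=\sum\mu(\ga)|\ga|<\infty$. Let $G=\sum_n\mu^{*n}$, and let $F(\ga)$
be the probability that the walk visits $\ga$. Then $G(\ga)=G(e)F(\ga)$,
and $G(e)<\infty$ by \eqref{eq:kesten}. Optional stopping gives
$F(\ga)\,\ga\nu\le\nu$. Evaluating this on a shadow, we get
$G(\ga)\le C\nu(O_{R_0}(\ga))$. For $n\le N$, Markov's inequality gives
$\PP(|w_n|\le2\ell N)\ge\frac12$. Hence, with $T=2\ell N$,
\[
\frac N2\le\sum_{|\ga|\le T}G(\ga)\le C\sum_{|\ga|\le T}\nu(O_{R_0}(\ga))
\le C\int\bigl|\{t\le T+1:D_\xi(t)\le R'\}\bigr|\,d\nu(\xi)
\]
for a constant $R'$. The last step uses \eqref{eq:proj} and the
multiplicity bound. By \eqref{eq:convex}, the right side is at most
\[
C\int_{W_\La}\bigl|\{0\le t\le T+1:D_v(t)\le R'+R_1\}\bigr|\,d\tilde m(v).
\]
The set $\{v:D_v(0)\le R'+R_1\}$ has finite $m$-measure. If $m$ were
infinite, ergodicity and Birkhoff's theorem would make the integrand $o(T)$
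almost everywhere. The integral would then be $o(N)$ by dominated
convergence, a contradiction.
\end{proof}

\subsection{Exponential moments}

\begin{proof}[Proof of Theorem \ref{thm:moment}(2)]
Suppose that $\Ga$ is strongly positively recurrent. Choose $r$ so large
that $\delta(\Ga_r)<\alpha$ and that almost every ray returns to $\Ga K_r$
at arbitrarily large times. The latter is possible because the flow is
conservative and ergodic. There is a $c>0$ with
\begin{equation}\label{eq:spr}
\sum_{\ga\in\Ga_r,\ |\ga|\ge l}e^{-\alpha|\ga|}\le Ce^{-cl}\qquad(l\ge0).
\end{equation}
An \emph{excursion} of $\xi$ is a component of $\{t:D_\xi(t)>r\}$. Call it
\emph{long} if its length is at least $L$, a large integer to be chosen.
Let $E_n$ be the set of $\xi$ whose long excursions beginning before time
$n$ have total length at least $n/4$. We show that $\nu(E_n)$ decays
exponentially. The constants below do not depend on $L$.

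Let these excursions be $(a_1,b_1),\dots,(a_k,b_k)$, in order. Choose
$x_i,y_i\in\Ga$ with $\xi_{a_i}\in x_iK_r$ and $\xi_{b_i}\in y_iK_r$, and
put $y_0=e$. Let $h_i=y_{i-1}^{-1}x_i$ and $h_i'=x_i^{-1}y_i$. Then
$h_i'\in\Ga_r$ and $y_k=h_1h_1'\cdots h_kh_k'$. Moreover
\[
\xi\in O_r(y_k),\qquad|y_k|\ge\sum_i(|h_i|+|h_i'|)-Ck.
\]
Fix the integers $\lfloor a_i\rfloor$ and $l_i=\lfloor b_i-a_i\rfloor$.
They determine each $|h_i|$ up to a bounded error, and $|h_i'|\ge l_i-2r$.
Sum the shadow estimate over the $h_i$ using \eqref{eq:growth}, and over
the $h_i'$ using \eqref{eq:spr}. The set of $\xi$ with these data then has
measure at most $C^ke^{-c\sum l_i}$. On $E_n$ we have $l_i\ge L$ and
$\sum l_i\ge n/4-k$. Hence
\[
\nu(E_n)\le e^{-cn/8}\sum_k\binom nk\bigl(Ce^{-cL/2}\bigr)^k
=e^{-cn/8}\bigl(1+Ce^{-cL/2}\bigr)^n\le e^{-cn/16}
\]
once $L$ is large enough.

Take $R=r+L$. If an integer $p<n$ is not good for $\xi$, then
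$D_\xi(u)>R+(p-u)/2$ for some $u\le p$. This $u$ lies in an excursion
$(a,b)$, and $D_\xi(u)\le r+b-u$. So the excursion is long, and
$a<p<a+2(b-a)$. Each long excursion therefore accounts for at most
$3(b-a)$ integers which are not good. Outside $E_n$ we obtain
$N_\xi(n)\ge n/4$. Thus $\int q^{N_\xi(n)}d\nu\le q^{n/4}+e^{-cn/16}$, and
Proposition \ref{prop:quant} gives an exponential moment.

Conversely, suppose that $\mu*\nu=\nu$ and $\sum\mu(\ga)e^{c|\ga|}<\infty$.
For $r$ large and an integer $T\ge r$, let
\[
A_T=\{\xi:D_\xi(t)\ge r-1\text{ for all }t\in[T/2,5T/2]\}.
\]
Let $N=KT$, where $K$ is an integer to be chosen. Let $\eta$ have law $\nu$
and be independent of the walk. Put $\xi=w_N\eta$, which has law $\nu$, and
$p_i=(w_i\cdot\xi)$.

If $p_N<2T$, then either $|w_N|\le5T$ or $P_{w_N}(\xi)\le e^{-\alpha T}$.
The first event has probability at most $Ce^{5\alpha T}\varrho^{KT}$, by
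\eqref{eq:growth} and \eqref{eq:kesten}. The second has probability
\[
\sum_\ga\mu^{*N}(\ga)\,\ga\nu\{P_\ga\le e^{-\alpha T}\}\le e^{-\alpha T}.
\]
Fix $K$, independently of $r$, so that $\PP(p_N<2T)\le Ce^{-\alpha T}$.

Now suppose that $\xi\in A_T$ and $p_N\ge2T$. The sequence $(p_i)$ starts
at $0$, so it crosses $[T,2T]$. We always have $|p_i-p_{i-1}|\le|g_i|$.
Consider a step with $|g_i|\le r/2$ for which the interval between
$p_{i-1}$ and $p_i$ meets $[T,2T]$. Then $p_{i-1}\in[T/2,5T/2]$. By
\eqref{eq:proj} and the definition of $A_T$,
\[
|w_{i-1}|-p_{i-1}=(o\cdot\xi)_{w_{i-1}o}\ge r-C_0,
\]
with an absolute constant $C_0$. So
$(w_{i-1}\cdot w_i)\ge|w_{i-1}|-|g_i|\ge p_{i-1}+r/2-C_0$. By
\eqref{eq:strong},
\[
|e^{-p_i}-e^{-p_{i-1}}|\le e^{C_0-r/2}e^{-p_{i-1}}.
\]
For large $r$ this gives $|p_i-p_{i-1}|\le2e^{C_0-r/2}$. We conclude that
\[
\sum_{i=1}^N\varphi_r(|g_i|)\ge T,\qquad\text{where }
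\varphi_r(t)=2e^{C_0-r/2}+t\,\one_{\{t>r/2\}}.
\]
By dominated convergence, $\sum\mu(\ga)e^{c\varphi_r(|\ga|)}\to1$ as
$r\to\infty$. Fix $r$ so that this sum is at most $e^{c/2K}$. By Markov's
inequality, the last event has probability at most $e^{-cT/2}$. Therefore
\[
\nu(A_T)\le Ce^{-\alpha T}+e^{-cT/2}.
\]

Finally, let $\ga\in\Ga_r$ with $3T\le|\ga|<3T+3$, and let
$\xi\in O_{R_0}(\ga)$. The endpoints of $[o,\xi_{|\ga|}]$ are within a
distance depending only on $r$ and $R_0$ of those of the segment which
places $\ga$ in $\Ga_r$. In a CAT$(-1)$ space two such segments are
exponentially close away from their ends. For large $T$ it follows that
$\xi\in A_T$. By Lemma \ref{lem:shadow},
\[
\sum_{\ga\in\Ga_r,\ 3T\le|\ga|<3T+3}e^{-\alpha|\ga|}\le C\nu(A_T).
\]
The right side decays exponentially in $T$, so $\delta(\Ga_r)<\alpha$.
\end{proof}

It remains to prove the last sentence of Theorem \ref{thm:moment}. By
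\eqref{eq:growth}, a measure with finite first moment has finite entropy.
For a proper nonelementary action on a geodesic hyperbolic space and a
nondegenerate $\mu$ of finite entropy, the walk converges to $\pa X$, and
$\pa X$ with the hitting measure is the Poisson boundary
\cite{Kai00,CFFT}. By Lemma \ref{lem:atom}, $w_n\nu$ converges to the Dirac
mass at the limit point of the walk. Since $\nu$ is stationary, it is the
hitting measure.

\section{Application to free and affine groups}\label{sec:ex}

We close with examples showing that the hypotheses of continuity and
properness cannot be dropped.

\begin{example}[Continuity]
Let the free group $F_2$ act on its Cayley tree, and let $\nu_0$ be the
uniform measure on the boundary. As in an example of \cite{CM1}, take a
closed nowhere dense set $A$ with $\nu_0(A)>0$. Let $\nu$ be the
normalization of $(1+\one_A)\nu_0$. This is a radial quasiconformal
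measure. We claim that it is not stationary for any nondegenerate $\mu$.

If it were, then $\mu*\nu_0\le(1+\one_A)\nu_0$. The density
$f=\sum\mu(\ga)\,d\ga\nu_0/d\nu_0$ is lower semicontinuous, so $\{f>1\}$ is
open. This set meets the complement of $A$ in an open null set, so it is
contained in $A$ and is therefore empty. Since $\nu_0(f)=1$, we get
$\mu*\nu_0=\nu_0$. By subtraction, $\one_A\nu_0$ is stationary. Its support
is then a nonempty closed invariant subset of $A$, which contradicts
minimality of the boundary action.
\end{example}

\begin{example}[Properness and symmetry]
Let $\Ga$ be the group of maps $z\mapsto2^kz+b$, with $k\in\mathbb Z$ and
$b\in\mathbb Z[\frac12]$, acting on the upper half plane. Let
$d\nu=dx/\pi(1+x^2)$. The action is cobounded, so every boundary point is
radial, and $\nu$ is conformal and continuous. The group is amenable. By
Theorems \ref{thm:basis} and \ref{thm:build}, $(\pa\HH^2,\nu)$ is the
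Poisson boundary of a random walk on $\Ga$.

Let $A=[-1,1]$. For every $\ga$, one of $\ga A$ and $\ga^{-1}A$ is an
interval of length at most $2$, and so has measure at most $\frac12$. Thus
$\nu$ is not symmetrically SAT. By Theorem \ref{thm:stat} and Lemma
\ref{lem:nec}, no measure equivalent to $\nu$ is stationary for a symmetric
nondegenerate $\mu$.
\end{example}

\begin{example}[Properness and maximality]
Let $F_2\times F_2$ act on the Cayley tree of the first factor. The measure
$\nu_0$ is stationary by Theorem \ref{thm:stat}. The boundary action has a
nonamenable kernel, so it is not amenable, and it is not the Poisson
boundary of any nondegenerate walk. In general, Corollary \ref{cor:fatou}
and Theorem \ref{thm:abstract} show that amenability of the boundary action
is the only obstruction for a radial measure class.
\end{example}

\end{document}
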